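# Circle maps with several breaks: a rigidity threshold and the failure of renormalization hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goncharuk, Gorbovickis and Yampolsky proved $C^{1+\gamma}$ rigidity for circle maps of bounded type whose breaks are all small and remain separated under renormalization. We remove the separation hypothesis and allow large breaks: only their sum $B$ must be small. The condition is that $|B|M$ is small, where $M$ bounds the partial quotients, and this order is sharp. When $|B|M$ is large, we construct a continuum of break-equivalent piecewise Möbius maps with pairwise singular conjugacies. Such examples exist for almost every rotation number. We also exhibit non-hyperbolic periodic points of renormalization with two breaks.

## 1. Introduction

A *map with breaks* is an orientation-preserving homeomorphism $f$ of $\mathbb T=\mathbb R/\mathbb Z$ that is $C^{2+\kappa}$ for some $\kappa>0$, with positive derivative, on each of finitely many closed arcs covering $\mathbb T$. The *sizes* of its breaks $x_1,\dots,x_k$ and its *total break* are
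$$\beta_i=\log\frac{Df(x_i+)}{Df(x_i-)},\qquad B=\sum_i\beta_i=-\int\frac{D^2f}{Df}\,dx .$$

The rotation number $\alpha=[a_1,a_2,\dots]$ is always irrational, and $q_n$ are the denominators of its convergents. By Denjoy's theorem [H, Ch. VI], $f=H_fRH_f^{-1}$, where $Rx=x+\alpha$. The *positions* of the breaks are the points $c_i=H_f^{-1}(x_i)$, defined up to a common translation.

Two maps with the same rotation number, positions and sizes are *break-equivalent*. The rigidity problem asks whether the conjugacy $h=H_gH_f^{-1}$ between them is smooth.

### Previous results

* For one break, rigidity was proved by Khanin–Khmelev [KK] and Khanin–Teplinsky [KT] for special classes of $\alpha$. Khanin–Kocić–Mazzeo [KKM] proved $C^1$ rigidity for almost every $\alpha$.
* For several breaks with $B=0$, $C^1$ rigidity was proved by Cunha–Smania [CS] for bounded Rauzy–Veech combinatorics. Berk–Trujillo [BT] proved it for almost every combinatorics, in class $C^3$. Both results restrict the positions of the breaks.
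* For several breaks on distinct orbits with $B\ne0$, the best result we know is that of Goncharuk–Gorbovickis–Yampolsky [GGY1]; see also [GGY2]. They prove hyperbolicity of renormalization for bounded type and small $\sum|\beta_i|$. They deduce $C^{1+\gamma}$ rigidity when the breaks remain $\delta$-separated under renormalization and $\sum|\beta_i|$ is small in terms of $\delta$.

The authors of [GGY1] ask whether separation can be abandoned, and they expect hyperbolicity to persist for large breaks. Structural results on renormalization with arbitrary breaks appear in [GK] and [T].

### New results

**Theorem A (rigidity).** *For every $V>0$ there is $\varepsilon(V)>0$ with the following property. Let $f,g$ be break-equivalent, with $\sum|\beta_i|\le V$ and arbitrary positions.*

1. *If $(a_n)$ is bounded and $|B|\limsup a_n\le\varepsilon(V)$, then $h$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.*
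2. *If $B=0$ and $\log a_n=o(n)$, then $h$ is a $C^1$ diffeomorphism.*

*In both cases $\log Dg^{q_n}\circ h-\log Df^{q_n}\to0$ uniformly and exponentially fast.*

Part 1 contains the rigidity theorem of [GGY1] and answers the question about separation. That paper works with pairs of interval maps. To pass to circle maps, glue the endpoints, after a smooth change of coordinate that removes the break at the gluing point.

**Theorem B (non-rigidity).** *Let $b_1,\dots,b_k$ be nonzero reals with sum $1$, at least two of them positive. There are a constant $A$ and a nonempty open set $\mathcal U\subset\mathbb T^k$ with the following property. Let $B>0$, let $c_1,\dots,c_k\in\mathbb T$ be distinct, and suppose that for infinitely many even $n$*
$$a_{n+1}\ge A\max(1,1/B),\qquad (q_nc_1,\dots,q_nc_k)\in\mathcal U. \tag{1}$$
*Then there is a continuum of piecewise Möbius maps with rotation number $\alpha$, positions $c_i$ and sizes $Bb_i$, such that the conjugacy $h$ between any two of them is singular. If $k=2$, one can take $\mathcal U\ni(0,\frac12)$.*

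Theorem B has two consequences.

* **The order $1/M$ is sharp.** Take $\alpha=[M,M,\dots]$ and two breaks of size $B/2$ at positions $0$ and $\frac12$, with $0<B\le1$. The number $q_n$ is odd whenever $6\mid n$. So rigidity holds if $BM\le\varepsilon(1)$ and fails if $BM\ge A$. Both constants are absolute.
* **Rigidity typically fails, however small the breaks.** Suppose $B\neq0$ and at least two breaks have the sign of $B$. Then the conclusion of Theorem B holds for almost every $(\alpha,c_1,\dots,c_k)$. Indeed, reflection reduces to $B>0$. For almost every $\alpha$, the first condition in (1) holds for infinitely many even $n$. By Weyl's theorem, $(q_nc_i)_i$ equidistributes along these $n$ for almost every $(c_i)$.

Let $\mathcal R$ be the renormalization operator on pairs, recalled in Section 5.

**Theorem C (non-hyperbolicity).** *For every $\beta>2\log(2+\sqrt3)$, the operator $\mathcal R^2$ has a piecewise Möbius fixed point with rotation number $(\sqrt3-1)/2$ and two breaks of size $\beta$. On the invariant manifold of piecewise Möbius pairs with these break sizes, $D\mathcal R^2$ has at this point two non-real eigenvalues of modulus one.*

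So the expected extension of hyperbolicity to large breaks is false.

Theorem A is proved directly, without constructing a horseshoe. We leave open the case where $|B|\limsup a_n$ is large and exactly one of several breaks has the sign of $B$.

**Method.** We treat Lebesgue measure as a conformal measure for the rotation. Such measures were studied in [DY] and [CG]; we prove the quantitative statements we need. The mixing estimate combines a Lasota–Yorke inequality [LY] with Doeblin's argument. Theorem B uses a continuation argument of Leray–Schauder type. Theorem C uses the Möbius pairs of [KV, KT] and trace functions, in the spirit of [GK].

## 2. Conformal measures

Write $S_r\psi=\sum_{0\le i<r}\psi\circ R^i$ and $m(F)=\int F\,dm$, and let $\|\cdot\|$ be the supremum norm. Put $q_{-1}=0$, $q_0=1$, $\Delta_{-1}=1$, $\Delta_0=\alpha$, and $\Delta_{n+1}=\Delta_{n-1}-a_{n+1}\Delta_n$. We use these standard facts:

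* $R^{q_n}$ is translation by $(-1)^n\Delta_n$.
* $\Delta_{n+2}\le\Delta_n/2$ and $\frac12\le q_n\Delta_{n-1}\le1$.
* Any $q_n$ consecutive points of an orbit cut $\mathbb T$ into arcs with lengths in $[\Delta_{n-1},2\Delta_{n-1})$.

A *potential* is a right-continuous function $\psi$ on $\mathbb T$ with bounded variation, finitely many discontinuities and zero Lebesgue mean. A probability measure $m$ is *conformal* for $\psi$ if $m(RZ)=\int_Ze^\psi dm$ for all Borel sets $Z$.

In this section all potentials have variation at most $W$. The constants $C>0$ and $\theta\in(0,1)$ may change from line to line. They **depend only on $W$, and not on $\alpha$**. We have
$$\|S_{q_n}\psi\|\le W,\qquad \sum_{i<q_n}\operatorname{Var}_J(\psi\circ R^i)\le W\quad\text{if }|J|\le\Delta_{n-1}. \tag{2}$$
The first bound is the Denjoy–Koksma inequality [H]. The second holds because the arcs $R^iJ$ have disjoint interiors.

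Lift a conformal measure $m$ periodically to $\mathbb R$ and put $\ell_n(x)=m[x-\Delta_{n-1},x+\Delta_{n-1}]$.

**Lemma 1.** *The measure $m$ has full support and no atoms. For $N\ge n\ge0$,*
$$\sum_{i<q_n}\ell_N(R^ix)\le C\theta^{N-n}. \tag{3}$$
*For $0\le i<q_n$,*
$$C^{-1}\ell_n(R^ix)\le\frac{e^{S_i\psi(x)}}{\sum_{j<q_n}e^{S_j\psi(x)}}\le C\ell_n(R^ix). \tag{4}$$

*Proof.* The support is closed and invariant, so it is $\mathbb T$. The interval defining $\ell_{n+4}(x)$ and its translate by $3\Delta_{n+3}$ are disjoint, and both lie in the interval defining $\ell_n(x)$. By (2), $\ell_n\ge(1+e^{-3W})\ell_{n+4}$.

The bounds on gaps give $1\le\sum_{i<q_n}\ell_n(R^ix)\le3$. This proves (3), which excludes atoms. By (2), the ratio $\ell_n(R^ix)/(e^{S_i\psi(x)}\ell_n(x))$ lies in $[e^{-W},e^W]$. This gives (4). ∎

### Mixing

Let $I_n$ be the arc of length $\Delta_n$ between $0$ and $(-1)^n\Delta_n$, closed on the left and open on the right. For $n\ge1$, the *base arcs of level $n$* are $I_{n-1}$ and $I_n$. The first return time to their union is $q_n$ on $I_{n-1}$ and $q_{n-1}$ on $I_n$. The iterates of the base arcs before return form the dynamical partition $\mathcal P_n$.

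An *$n$-column* is the orbit segment of a point of a base arc, up to but excluding its first return. We let $\mathcal P_0$ be trivial, and $0$-columns are single points. The partition $\mathcal P_{n+1}$ refines $\mathcal P_n$. An $(n+1)$-column is a concatenation of at most $a_{n+1}$ $n$-columns of height $q_n$ and at most one of height $q_{n-1}$.

Define $E_nF$ to be constant on each $n$-column $x,\dots,R^{r-1}x$, with value
$$\sum_{i<r}w_i(x)F(R^ix),\qquad w_i(x)=\frac{e^{S_i\psi(x)}}{\sum_{j<r}e^{S_j\psi(x)}}.$$
For any conformal $m$, this is the conditional expectation given the $n$-column. In particular $E_NE_n=E_N$ for $N\ge n$.

**Lemma 2.** *If $F$ is constant on the atoms of $\mathcal P_n$, then $\|E_NF-m(F)\|\le C\theta^{N-n}\|F\|$ for $N\ge n$.*

*Proof.* We may assume $n\ge1$. For a right-continuous $G$ that is constant on $n$-columns, let $v_n(G)$ be the sum of its variations on the two base arcs.

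For $x,y$ in one base arc $I$, of any level,
$$\sum_i|w_i(x)-w_i(y)|\le2\max_i|S_i\psi(x)-S_i\psi(y)|.$$
By (2), $\sum_i\operatorname{Var}_Iw_i\le2W$. In particular $v_n(E_nF)\le4W\|F\|$.

Now take $G$ as above with $v_n(G)<\infty$, normalized by $\inf G=0$. Let $N=n+l$ with $l\ge1$.

*Variation.* On a base arc $I$ of level $N$, group the terms of $E_NG$ by $n$-columns:
$$E_NG(x)=\sum_tP_t(x)G(R^tx).$$
Here the $R^tI$ are disjoint subarcs of the base arcs of level $n$, and $P_t$ is the total weight of one $n$-column. By (3) and (4), $P_t\le C\theta^l$. Therefore
$$v_N(E_NG)\le C\theta^lv_n(G)+4W\operatorname{osc}G. \tag{5}$$

*Oscillation.* Put $G_*(y)=\inf\{G(z):|z-y|\le\Delta_{N-2}\}$. By (4) and the bounds on gaps, $E_NG\ge\rho\,m(G_*)$ for some $\rho=\rho(W)\in(0,1)$. By Fubini's theorem,
$$m(G-G_*)\le\int\ell_{N-1}\,|dG|\le C\theta^l\big(v_n(G)+\operatorname{osc}G\big).$$
The last step uses (3). Indeed, $|dG|$ consists of its restrictions to the interiors of the base arcs, transported along the columns, and of jumps of size at most $\operatorname{osc}G$ along two orbit segments of length at most $q_n$.

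Apply the same bounds to $\sup G-G$ and add. This gives
$$\operatorname{osc}E_NG\le(1-\rho)\operatorname{osc}G+C\theta^l\big(v_n(G)+\operatorname{osc}G\big). \tag{6}$$

For a large fixed $l=l(W)$, inequalities (5) and (6) show that the quantity $\operatorname{osc}+\frac{\rho}{8W+8}\,v$ contracts by the factor $1-\rho/4$ every $l$ levels. Start from $G=E_nF$. Averaging never increases the oscillation and it preserves $m(F)$, so the lemma follows. ∎

**Lemma 3.** *Every potential has exactly one conformal measure. If potentials $\psi_j$ of variation at most $W$ converge to a potential $\psi$, locally uniformly off a finite set, then their conformal measures converge weakly to that of $\psi$.*

*Proof.* Uniqueness follows from Lemma 2, since $E_N$ does not depend on $m$.

By (3), every weak limit of the conformal measures $m_j$ has no atoms. So the identity $m_j(F)=m_j(e^{\psi_j}F\circ R)$ passes to the limit for continuous $F$. This proves the convergence statement. By mollification, it also reduces existence to continuous $\psi$.

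For continuous $\psi$, the Schauder–Tychonoff theorem gives a fixed point $m$ of $m\mapsto R_*(e^\psi m)/m(e^\psi)$. Then $m(e^\psi)^{q_n}=m(e^{S_{q_n}\psi})\in[e^{-W},e^W]$ for all $n$. Hence $m(e^\psi)=1$ and $m$ is conformal. ∎

An *$n$-rectangle* is a set $T=\bigcup_{i<r}R^iJ$, where $J=[x,y)$, $|J|\le\Delta_{n-1}$ and $1\le r\le q_n$. This union is disjoint. For a signed measure $\nu$, put
$$\|\nu\|_n=\sup\{|\nu(T)|:T\text{ is an $n$-rectangle}\}.$$

**Lemma 4.** *Let $T$ be an $n$-rectangle.*

(a) *For $j\ge n$, we have $\|E_j1_T-m(T)\|\le C\theta^{j-n}$.*

(b) *If $j\le n$ and $F$ is constant on the atoms of $\mathcal P_j$, then $|m(F1_T)-m(F)m(T)|\le C\theta^{n-j}\|F\|$.*

*Proof.* Let $l=\lfloor(n+j)/2\rfloor$.

(a) The boundary of $T$ lies in two orbit segments of length at most $q_n$. By (3), there are unions $T^-\subset T\subset T^+$ of atoms of $\mathcal P_l$ with $m(T^+\setminus T^-)\le C\theta^{l-n}$. Apply Lemma 2 to $1_{T^\pm}$.

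(b) Let $T'$ be the union of the $l$-columns contained in $T$. A column that meets both $T$ and its complement must meet $J\cup R^{r-1}J$. Hence
$$T\setminus T'\subset\bigcup_{|i|<q_l}R^i(J\cup R^{r-1}J).$$
By (3), this set has measure at most $C\theta^{n-l}$. Finally $m(F1_{T'})=m(1_{T'}E_lF)$, and Lemma 2 applies. ∎

### Dependence on the potential

Let $\phi$ be a continuous potential and put $d_j=\|d\phi\|_j$. By definition,
$$|S_r\phi(x)-S_r\phi(y)|\le d_j\qquad\text{if }r\le q_j,\ |x-y|\le\Delta_{j-1}. \tag{7}$$
It follows that
$$\|S_{q_j}\phi\|\le2d_j. \tag{8}$$
Indeed, $S_{q_j}\phi$ vanishes at some point $x$. For $i<q_j$ we then have $S_{q_j}\phi(R^ix)=S_i\phi(R^{q_j}x)-S_i\phi(x)$, which has modulus at most $d_j$. Every point lies within $\Delta_{j-1}$ of one of these $R^ix$.

The next estimate is the main tool for Theorem A.

**Proposition 5.** *Let $\psi_0,\psi_1$ be potentials of variation at most $W$, with conformal measures $m_0,m_1$. If $\phi=\psi_1-\psi_0$ is continuous, then*
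$$\|m_1-m_0\|_n\le C\sum_{j\ge0}\theta^{|n-j|}a_{j+1}\|d\phi\|_j .$$

*Proof.* Write each point as $y=R^{i_j}\pi_jy$, where $\pi_jy$ is the first point of its $j$-column and $i_j=i_j(y)$. By (8) and the structure of columns, every Birkhoff sum of $\phi$ of length $i_{j+1}-i_j$ is bounded by
$$e_j=2a_{j+1}d_j+2d_{j-1}\qquad(d_{-1}=0).$$

For $N>n$, decompose $\Omega(y)=S_{i_N}\phi(\pi_Ny)$ as
$$\Omega=\sum_{j<n}F_j+\sum_{n\le j<N}G_j+Q,$$
where
$$F_j=S_{i_{j+1}}\phi(0)-S_{i_j}\phi(0),\qquad G_j=S_{i_{j+1}-i_j}\phi(\pi_{j+1}y),\qquad Q=S_{i_n}\phi(\pi_ny)-S_{i_n}\phi(0).$$
The function $F_j$ is constant on the atoms of $\mathcal P_{j+1}$, and $G_j$ is constant on $j$-columns. Both are bounded by $e_j$. By (7), $|Q|\le d_n$.

Let $m_t$ and $E^t_j$ correspond to $\psi_0+t\phi$, for $0\le t\le1$. Fix an $n$-rectangle $T$. Let $\operatorname{Cov}$ be the covariance for the probability measure $F\mapsto E_N^tF(0)$. Differentiating the weights gives
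$$\frac{d}{dt}E^t_N1_T(0)=\operatorname{Cov}(1_T,\Omega).$$

By Lemma 4(a),
$$|\operatorname{Cov}(1_T,G_j)|=|\operatorname{Cov}(E_j^t1_T,G_j)|\le C\theta^{j-n}e_j.$$

Every half-open arc is a $0$-rectangle. So Lemma 4(a) also shows that $E_N^tF(0)\to m_t(F)$ as $N\to\infty$, uniformly in $t$, for every right-continuous step function $F$. Thus each of the finitely many terms $\operatorname{Cov}(1_T,F_j)$ converges uniformly to the corresponding covariance for $m_t$. By Lemma 4(b), that covariance has modulus at most $C\theta^{n-j}e_j$.

Integrating in $t$ and letting $N\to\infty$ gives $|m_1(T)-m_0(T)|\le2d_n+C\sum_j\theta^{|n-j|}e_j$, as required. ∎

**Lemma 6.** *Let $\phi$ be a continuous potential with $\sum a_{j+1}d_j<\infty$. Then $\phi=u\circ R-u$ for a continuous function $u$, and*
$$|u(x)-u(y)|\le2\sum_{j\ge n}a_{j+1}d_j\qquad\text{if }|x-y|\le\Delta_{n-1}.$$
*If $m$ is conformal for $\psi$ and $u$ is normalized by $m(e^u)=1$, then $e^um$ is conformal for $\psi+\phi$.*

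*Proof.* Every positive integer is a finite sum $\sum k_jq_j$ with $0\le k_j\le a_{j+1}$. By (8), the Birkhoff sums of $\phi$ are uniformly bounded. The Gottschalk–Hedlund theorem then gives $u$.

Every $t\in[0,\Delta_{n-1}]$ has a greedy expansion $\sum_{j\ge n}k_j\Delta_j$ with $0\le k_j\le a_{j+1}$. By (8), $|u(x+\Delta_j)-u(x)|\le2d_j$. This gives the estimate. The last statement is a change of variables. ∎

## 3. Proof of Theorem A

Let $f$ be a map with breaks. Put $\psi_f=\log Df\circ H_f$, using right derivatives, and $m_f(Z)=|H_f(Z)|$. The mean of $\psi_f$ is zero, by the Denjoy–Koksma inequality and the identity $\int Df^{q_n}=1$. So $\psi_f$ is a potential, and $m_f$ is its conformal measure.

In both parts of the theorem, $\log a_n=o(n)$. We call a sequence *exponentially small* if it is $O(\lambda^n)$ for some $\lambda<1$. Here the constants may depend on $f$ and $g$.

Call a bounded function $F$ *regular* if its distance in $L^1(m_f)$ to the functions constant on the atoms of $\mathcal P_j$ is exponentially small in $j$. The approximants can be taken bounded by $\|F\|$. Lemma 4(b) with $j=\lfloor n/2\rfloor$ shows that
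$$\|Fm_f-m_f(F)\,m_f\|_n\ \text{ is exponentially small for regular }F. \tag{9}$$

**Step 1: replacing the nonlinearity by its mean.** We have
$$d\psi_f=\sum\beta_i\delta_{c_i}+N_f\,m_f,\qquad N_f=\frac{D^2f}{Df}\circ H_f,\qquad m_f(N_f)=-B.$$
The function $N_f$ is regular. Indeed, $D^2f/Df$ is piecewise Hölder, and by (3) the $H_f$-images of the atoms of $\mathcal P_j$ are exponentially short.

Let $\tilde\psi_f$ be the potential with
$$d\tilde\psi_f=\sum\beta_i\delta_{c_i}-Bm_f,$$
and let $\tilde m_f$ be its conformal measure. The variation of $\tilde\psi_f$ is at most $2V$.

By (9), $\|d(\tilde\psi_f-\psi_f)\|_n$ is exponentially small. Lemmas 6 and 3 give $\tilde m_f=e^{u_f}m_f$, where the oscillation of $u_f$ on arcs of length $\Delta_{n-1}$ is exponentially small. So $e^{u_f}$ is regular, and (9) shows that $\|\tilde m_f-m_f\|_n$ is exponentially small. The same statements hold for $g$.

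**Step 2: comparing the two maps.** By break-equivalence, $\tilde\psi_g-\tilde\psi_f$ is continuous and
$$d(\tilde\psi_g-\tilde\psi_f)=-B(m_g-m_f). \tag{10}$$
We claim that the norms $\|\cdot\|_n$ of this measure are exponentially small. This is trivial if $B=0$.

Otherwise put $M=\limsup a_n$ and $D_n=\|m_g-m_f\|_n\le1$. Apply Proposition 5 to $\tilde\psi_f$ and $\tilde\psi_g$, with $W=2V$. Together with Step 1, it gives
$$D_n\le C|B|M\sum_j\theta^{|n-j|}D_j+K\lambda^n .$$
Here $C$ and $\theta$ depend only on $V$. The last term absorbs the finitely many $j$ with $a_{j+1}>M$, and we may assume $\sqrt\theta\le\lambda<1$.

Define $\varepsilon(V)$ by
$$C\varepsilon(V)\sum_{l\in\mathbb Z}\theta^{|l|/2}=\tfrac12.$$
For $t>0$, the number $Q_t=\sup_nD_n/(\lambda^n+t)$ is finite. Since $\lambda^j+t\le\theta^{-|n-j|/2}(\lambda^n+t)$, we get $Q_t\le Q_t/2+K$. Letting $t\to0$ gives $D_n\le2K\lambda^n$, which proves the claim.

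**Step 3: smoothness.** Apply Lemmas 6 and 3 to (10), and combine the result with Step 1. We obtain
$$m_g=e^um_f,\qquad \psi_g-\psi_f=u\circ R-u,$$
where the oscillation of $u$ on arcs of length $\Delta_{n-1}$ is exponentially small. Hence $h$ is a $C^1$ diffeomorphism with $Dh=\exp(u\circ H_f^{-1})$. Also $S_{q_n}(\psi_g-\psi_f)=u\circ R^{q_n}-u$ is exponentially small.

If $(a_n)$ is bounded, then (2) gives $\ell_n\le K_1\ell_{n+1}$ for the measure $m_f$, with $K_1$ independent of $n$. So an arc of length at least $\Delta_n$ has $m_f$-measure at least $K_1^{-n-3}$. Comparing this with the oscillation bound for $\Delta_n<|x-y|\le\Delta_{n-1}$ shows that $u\circ H_f^{-1}$ is Hölder. ∎

## 4. Proof of Theorem B

We reverse the correspondence of Section 3. Given a potential $\psi$ with conformal measure $m$, the map $H(x)=m[0,x]$ is a homeomorphism by Lemma 1. The *associated map* $f=HRH^{-1}$ has derivative $e^{\psi\circ H^{-1}}$.

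The idea is as follows. When $a_{n+1}$ is large, the image of $m$ under $x\mapsto q_nx$ can concentrate near either of two points. We show that this choice can be made independently at infinitely many levels $n$.

### Wells

Put $s(t)=\frac12-\{t\}$ and $\sigma(t)=\frac12\{t\}(1-\{t\})$. Then $\sigma'=s$ and $ds=\delta_0-dt$. For a configuration $(t_1,\dots,t_k)\in\mathbb T^k$ and a point $p\in\mathbb T$, define
$$\Sigma(t)=\sum b_is(t-t_i),\qquad U_p(t)=\sum b_i\sigma(t-t_i)-\sigma(t-p).$$
Since $\sum b_i=1$, the function $U_p$ is piecewise linear, and $\Sigma$ has slope $-1$ between its jumps.

Call $p$ a *well* if it is the unique global maximum point of $U_p$ and $\Sigma(p-)\ge0\ge\Sigma(p+)$.

**Lemma 7.** *Some configuration has two distinct wells. For $k=2$, the configuration $(0,\frac12)$ does.*

*Proof.* Suppose some entry, say $b_1$, lies in $(0,1)$. Put $t_1=0$ and all other $t_i=\frac12$. On $(0,\frac12)$ we have $\Sigma(t)=p-t$, where $p=b_1/2$. The function $U_p$ has slope $\frac12$ on $(0,p)$, has slope $-\frac12$ on $(p,\frac12)$, and is affine on $(\frac12,1)$. So $p$ is a well. By symmetry, so is $-p$.

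Otherwise we may assume $b_1,b_2\ge1$. For small $d>0$, put $t_1=-b_2d$, $t_2=b_1d$, and all other $t_i=0$. Then
$$\Sigma=s+b_11_{[t_1,0)}-b_21_{[0,t_2)}.$$
Up to a constant, $U_0$ is a tent function of height $b_1b_2d$, supported on $[t_1,t_2]$, with its peak at $0$. Also $\Sigma(0-)=b_1-\frac12>0>\frac12-b_2=\Sigma(0+)$. So $0$ is a well.

On $[-\frac12,\frac12]$ we have $U_{1/2}=U_0+|t|/2+\text{const}$, and $\Sigma(\frac12)=0$. So $\frac12$ is also a well when $d$ is small. ∎

### Concentration at a well

**Lemma 8.** *Let $p$ be a well of $(t_i)$. For every sufficiently small $r>0$ there are $\eta\in(0,r/100)$ and $K$, depending only on $(b_i)$, $(t_i)$, $p$ and $r$, with the following property.*

*Let $B>0$, let $n$ be even, and put $q=q_n$ and $\tau=q_n\Delta_n$. Let $\omega$ be a probability measure with no atoms outside one point $c_*$. Let $\psi$ be the potential with*
$$d\psi=B\Big(\sum b_i\delta_{c_i}-\omega\Big),$$
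*and let $m$ be its conformal measure. Suppose that the associated map is Möbius between consecutive points of $H(\{c_1,\dots,c_k,c_*\})$, and that*
$$\tau\le\eta,\qquad|qc_i-t_i|\le\eta,\qquad|qc_*-p|\le\eta,\qquad\omega\{y:|qy-p|>r\}\le\eta.$$
*Then $m\{x:|qx-p|\ge r/2\}\le Ke^{-B/(K\tau)}$.*

*Proof.* Rotate coordinates so that $p=0$. Write $U=U_0$ and $\Delta=\Delta_n$. Fix $r_0\in(0,1/10]$ such that no $t_i$ satisfies $0<|t_i|\le2r_0$. Fix $\gamma_0>0$ such that $U(0)-U(t)\ge3\gamma_0$ for $|t|\ge r_0$.

Take $r\le\min(\gamma_0,r_0/2)$, and then take $\eta$ sufficiently small. Implied constants depend only on $(b_i)$.

We have
$$\psi(x)=B\Big(\sum b_is(x-c_i)-\int s(x-y)\,d\omega(y)\Big).$$
Since $n$ is even, $\alpha=(P+\Delta)/q$ with $P$ an integer coprime to $q$. The function $s(x)+x$ is nondecreasing on $\mathbb R$, and $\sum_{i<q}s(x+i/q)=s(qx)$. Therefore
$$s(qx)-\tau\le S_qs(x)\le s(qx+\tau)+\tau. \tag{11}$$

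*The region $|qx|\ge r_0$.* Sum (11) along an orbit of $R^q$, which is translation by $\Delta$. Comparing the resulting Riemann sums with an integral gives
$$\tau S_{qj}s(x)=\sigma(qx+j\tau)-\sigma(qx)+O(\tau)\qquad(0\le j\tau\le1).$$
As $\sigma$ is $\frac12$-Lipschitz, it follows that
$$\Big|\frac\tau BS_{qj}\psi(x)-U(qx+j\tau)+U(qx)\Big|\le r+O(\eta).$$

Divide $\{|t|\ge r_0\}$ into $O(1/\eta)$ arcs $Y$ of length at most $\eta$. For each $Y$, choose $j$ with $0\le j\tau\le1$ and $Y+j\tau\subset[-2\eta,2\eta]$ modulo $1$. Then $S_{qj}\psi\ge\gamma_0B/\tau$ on $\{qx\in Y\}$. The image of this set under $R^{qj}$ has measure at most $1$, so
$$m\{qx\in Y\}\le e^{-\gamma_0B/\tau}.$$

*The region $r/2\le qx\le r_0$.* If $qx=\xi\in[r/4,r_0]$, then (11) gives
$$\frac1BS_q\psi(x)\le\int\big(\Sigma(\xi)-s(\xi-qy)\big)\,d\omega(y)+O(\eta).$$
Here $\Sigma(\xi)=\Sigma(0+)-\xi\le-\xi$. So for $|v|\le r$,
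$$\Sigma(\xi)-s(\xi-v)\le-\tfrac12-v+1_{v>\xi}.$$
Add this bound for some $\xi\in[r/4,r/2]$ to the same bound with $r_0$ in place of $\xi$. The sum of the right sides is $-1-2v+1_{v>\xi}$. This is at most $-r/2$, both when $v>\xi$ and when $v\le\xi$.

Let $[x_0,x']$ be one of the $q$ components of $\{qx\in[r/4,r_0]\}$, and let $x\in[x_0,x']$ satisfy $qx\in[r/4,r/2]$. For small $\eta$, we have shown that
$$S_q\psi(x)+S_q\psi(x')\le-Br/4.$$

For $0\le i<q$, multiplication by $q$ maps $R^i[x,x']$ into $[r/4,r_0+\tau]$. So these arcs avoid $c_1,\dots,c_k$ and $c_*$, and $f^q$ is Möbius on $H[x,x']$. A Möbius map multiplies the length of an interval by the geometric mean of its derivatives at the endpoints. Hence
$$m[x+\Delta,x']\le m[x+\Delta,x'+\Delta]\le e^{-Br/8}m[x,x'].$$
Apply this $\lfloor r/(4\tau)\rfloor$ times, starting from $x_0$, and sum over the components. We obtain
$$m\{qx\in[r/2,r_0]\}\le e^{-Br^2/(64\tau)}.$$

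*The region $-r_0\le qx\le-r/2$.* Here we use $f^{-q}$, for which $\log Df^{-q}(Hx)=-S_q\psi(x-\Delta)$. If $qx=\xi\in[-r_0,-r/4]$, then (11) gives
$$-\frac1BS_q\psi(x-\Delta)\le\int\big(s(\xi-qy)-\Sigma(\xi)\big)\,d\omega(y)+O(\eta).$$
Since $\Sigma(0-)\ge0$, we have $s(\xi-v)-\Sigma(\xi)\le-\frac12+v+1_{v\le\xi}$ for $|v|\le r$. The bounds for $\xi\in[-r/2,-r/4]$ and for $-r_0$ again add up to at most $-r/2$. The preceding argument, with left and right exchanged, gives the same estimate. ∎

### Construction of the maps

Take a configuration $(t_i)$ with wells $p^0\ne p^1$. Choose $r<|p^0-p^1|/10$, $\eta$ and $K$ so that Lemma 8 holds for both wells. Put
$$\mathcal U=\{(u_i):|u_i-t_i|<\eta\text{ for all }i\},\qquad\eta'=\eta e^{-B/2}.$$
Since $\tau=q_n\Delta_n\le1/a_{n+1}$, we can choose $A\ge1/\eta$, independent of $B$, so that (1) implies
$$\tau\le\eta,\qquad Ke^{-B/(K\tau)}\le\eta'/2. \tag{12}$$

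Let $\mathcal N$ be the infinite set of even $n$ satisfying (1). Fix any sequence $p(n)\in\{p^0,p^1\}$, $n\in\mathcal N$.

If $n<n'$ lie in $\mathcal N$, then $q_{n'}\ge q_n/\eta$. So each component of $\{|q_nx-p(n)|\le\eta\}$ contains a component of the corresponding set for $n'$. Hence there is a point $c_*$ with $|q_nc_*-p(n)|\le\eta$ for all $n\in\mathcal N$.

Take $C$ and $\theta$ from (3) for $W=B(1+\sum|b_i|)$. Let $\mathcal K$ be the set of probability measures $m$ such that $m(J)\le C\theta^N$ for all $N$ and all open arcs $J$ with $|J|\le\Delta_{N-1}$. This set is convex and weakly compact, and its elements have no atoms.

For $(t,m)\in[0,1]\times\mathcal K$, put $z(x)=m[c_1,x]$ for $x\in[c_1,c_1+1)$, and define
$$\lambda=e^{(1-t)B/2}-1,\qquad\omega=t\,\delta_{c_*}+\frac{2\lambda}{B(1+\lambda z)}\,m .$$
Then $\omega$ is a probability measure, and the density in its second term is at most $(1-t)e^{B/2}$.

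Let $\psi$ be the potential with $d\psi=B(\sum b_i\delta_{c_i}-\omega)$. It equals $-2\log(1+\lambda z)$ plus a step function with jumps only at the $c_i$ and $c_*$. It depends continuously on $(t,m)$ in the supremum norm. Let $\Phi_t(m)\in\mathcal K$ be its conformal measure. By Lemma 3, $\Phi$ is continuous.

If $\Phi_t(m)=m$, then $z=H(x)-H(c_1)$ is the Euclidean coordinate for the associated map. Between the marked points, its derivative is a constant times $(1+\lambda z)^{-2}$, so it is Möbius there. If also $t=0$, its breaks have exactly the positions $c_i$ and the sizes $Bb_i$.

Choose continuous functions $\chi_n:\mathbb T\to[0,1]$ that vanish where $|q_nx-p(n)|\le r/2$ and equal $1$ where $|q_nx-p(n)|\ge r$. For a finite nonempty set $\mathcal N'\subset\mathcal N$, put
$$\Gamma(m)=\max_{n\in\mathcal N'}m(\chi_n).$$
Let $t(m)\in[0,1]$ be a continuous function of $\Gamma(m)$ that equals $0$ when $\Gamma\le\eta'/2$ and equals $1$ when $\Gamma\ge\eta'$. By the Schauder–Tychonoff theorem, some $m\in\mathcal K$ satisfies $m=\Phi_{t(m)}(m)$.

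Either $t(m)=1$ or $\Gamma(m)<\eta'$. In both cases, for $n\in\mathcal N'$,
$$\omega\{|q_ny-p(n)|>r\}\le(1-t(m))\,e^{B/2}\,\Gamma(m)\le\eta.$$
So Lemma 8 applies, and (12) gives $\Gamma(m)\le\eta'/2$. Hence $t(m)=0$.

Let $\mathcal N'$ increase to $\mathcal N$ and take a weak limit. We obtain a measure $m$ with
$$\Phi_0(m)=m,\qquad m\{|q_nx-p(n)|\ge r\}\le\eta\quad\text{for all }n\in\mathcal N. \tag{13}$$
Its associated map is piecewise Möbius and has the required rotation number, positions and sizes.

### Singularity of the conjugacies

Let $m$ and $m'$ come from sequences $p(\cdot)$ and $p'(\cdot)$ that differ for infinitely many $n$. For such an $n$, take an arc $J$ of length $4r/q_n$ with $q_nJ=[p(n)-2r,p(n)+2r)$. Then $T_n=\bigcup_{i<q_n}R^iJ$ is an $n$-rectangle, and
$$\{|q_nx-p(n)|\le r\}\subset T_n\subset\{|q_nx-p(n)|\le3r\}.$$
By (13), $m(T_n)\ge1-\eta$ and $m'(T_n)\le\eta$.

Suppose that $\nu=m\wedge m'$ is nonzero. Approximate its density with respect to $m$ in $L^1(m)$ by functions constant on the atoms of some $\mathcal P_j$. Lemma 4(b) gives $\nu(T_n)-\nu(\mathbb T)m(T_n)\to0$. The same holds with $m'$ in place of $m$, which is a contradiction.

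So $m\perp m'$, which means that the conjugacy is singular. There is a continuum of binary sequences that pairwise differ infinitely often. This proves Theorem B. ∎

A $C^1$ conjugacy must send breaks to breaks, and a conjugacy is determined by the image of one point. So at most $k$ of these maps lie in one $C^1$ conjugacy class, and they represent a continuum of such classes.

## 5. Proof of Theorem C

The notation in this section is independent of the previous sections.

A *pair* consists of increasing maps $\eta$ on $[0,\xi(0)]$ and $\xi$ on $[\eta(0),0]$ with $\eta\xi(0)=\xi\eta(0)$. Its *height* $\chi$ is defined by $\xi^\chi\eta(0)\le0<\xi^{\chi+1}\eta(0)$. As in [GGY1], $\mathcal R$ replaces $(\eta,\xi)$ by $(\xi,\xi^\chi\eta)$ and rescales by $z\mapsto-z/\xi(0)$. The successive heights are the partial quotients of the rotation number of the pair.

### A self-similar pair with one break

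For $a>0$, let $\lambda\in(0,1)$ be the unique positive root of
$$(a+2)\,\lambda\,(a+a\lambda+\lambda^2)=a.$$
Put $c=a+a\lambda+\lambda^2$, $v=a+\lambda-1$ and $w=\lambda v/a$. Then $1+v>0$ and
$$c=1+v+\lambda v,\qquad c-a=\lambda(1+v),\qquad c\lambda(a+2)=a. \tag{14}$$
We have $c\to0$ as $a\to0$, and $c=1$ at $a=\sqrt3-1$. So $c$ takes every value in $(0,1]$.

Define
$$F=\begin{pmatrix}c&a\\-v&1\end{pmatrix},\qquad G=\begin{pmatrix}1&-c\\-w&c\end{pmatrix},\qquad L=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},$$
and put $F_1=LFL^{-1}$ and $G_1=LGL^{-1}$. The determinants $\det F=(1+v)^2$ and $\det G=c(1-\lambda)(1+v)/a$ are positive. Multiplying out with (14) gives
$$FG=(1+v)G_1,\qquad G_1F=\operatorname{adj}(G_1)F_1.$$
Divide $F$ and $G$ by the positive square roots of their determinants. In $SL_2(\mathbb R)$ these identities become
$$FG=G_1,\qquad G_1^2F=F_1. \tag{15}$$

As Möbius maps, $F$ has no pole on $[-1,0]$ and $G$ has no pole on $[0,a]$. They satisfy $F(0)=a$, $G(0)=-1$ and $F(-1)=G(a)=-\lambda$. So they define a circle homeomorphism $T$ of $[-1,a)$, equal to $F$ on $[-1,0)$ and to $G$ on $[0,a)$.

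We have
$$FG(0)=-\lambda<0<F^2G(0)=G_1(a)=\frac{a-c\lambda}{1+\lambda v},\qquad G_1^2(a)=\lambda a>0>G_1^3(a)=-\lambda^2.$$
So the first two heights of the pair $(G,F)$ are $1$ and $2$. By (15), this pair is fixed by $\mathcal R^2$. Its rotation number is therefore irrational and independent of $a$.

By Denjoy's theorem, $T$ is conjugate, by an increasing map fixing $0$, to the *translation case* $a=\sqrt3-1$. In that case $F(z)=z+a$ and $G(z)=z-1$.

Before normalization, the lower right entries of $FG$ and $GF$ are $c(1+v)$ and $1+v$. Hence the commutator $(GF)^{-1}FG$ fixes $0$ with multiplier $c^{-2}$. Choose $a$ so that $c=e^{-\beta/2}$.

### Pairs with two breaks

Consider pairs $(X,Y,E,s)$ with Möbius branches
$$\eta=E\ \text{ on }[0,X(0)],\qquad \xi=Y\ \text{ on }[E(0),s],\qquad\xi=X\ \text{ on }[s,0].$$
Both breaks have size $\beta$ when $Y^{-1}X$ fixes $s$, and $(EX)^{-1}YE$ fixes $0$, each with multiplier $e^\beta$.

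Such pairs, normalized by $E(0)=-1$, form a five-dimensional manifold $\mathcal M_\beta$ with local coordinates $X$, $s$ and $D^2Y(s)$. Indeed, these data determine $Y$. They then determine $E$ through its values at $0$ and $X(0)$ and the ratio of its derivatives at these two points.

Take the translation pair $E(z)=z-2$, $X(z)=Y(z)=z+\sqrt3-1$, with marked point $s=-\sqrt3$. Its heights are $2,1,2,1,\dots$, so its rotation number is $(\sqrt3-1)/2$. Following the orbits shows that, before rescaling, $\mathcal R^2$ is given by
$$\hat X=X^2EX,\qquad\hat Y=XYEX,\qquad\hat E=XYE,\qquad\hat s=(EX)^{-1}(s). \tag{16}$$
The inequalities that determine these itineraries are strict. So (16) holds near every pair that is topologically conjugate to this marked pair. It preserves both break sizes.

Now put
$$X=F,\qquad Y=F^{-1}GFG^{-1}F,\qquad E=F^{-1}GFG,\qquad s=F^{-1}G(0). \tag{17}$$
Substituting in (16) gives
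$$\hat X=FGFGF,\qquad\hat Y=GF^2GF,\qquad\hat E=GF^2G,\qquad\hat s=(FGF)^{-1}(0). \tag{18}$$
By (15), these are exactly the expressions (17) with $F_1,G_1$ in place of $F,G$. So (18) is the conjugate of (17) by the homothety $L$, as an identity in $SL_2(\mathbb R)$.

We must check that these data define a genuine pair. The maps (18) are the branches of the pair formed by $T^4$ on $[0,T^5(0)]$ and $T^5$ on $[T^4(0),0]$, with $\hat s=T^{-3}(0)$. This statement concerns only itineraries, so it suffices to verify it in the translation case. There it is immediate from
$$T^4(0)=2a-2,\qquad\hat s=1-2a,\qquad T^5(0)=3a-2.$$

In the translation case, (17) is the marked translation pair above. Hence in general (17) is a pair topologically conjugate to it. After normalization, it is a fixed point $\zeta$ of $\mathcal R^2$.

Both breaks of $\zeta$ have size $\beta$. Indeed, $(EX)^{-1}YE=(GF)^{-1}FG$, and $Y^{-1}X$ is conjugate to this map by $G^{-1}F$, which sends $s$ to $0$.

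### The eigenvalues

Lift $X,Y,E$ continuously to $SL_2(\mathbb R)$ near $\zeta$. Define functions on $\mathcal M_\beta$ by
$$t_{ij}=\operatorname{tr}(X^iY^jE),\qquad u_1=\operatorname{tr}X-\operatorname{tr}Y,\qquad u_0=t_{0,-1}-t_{1,-2}.$$
They are invariant under rescaling. The Cayley–Hamilton theorem gives
$$t_{i+1,j}+t_{i-1,j}-t_{i,j+1}-t_{i,j-1}=u_1t_{ij}.$$
Adding the cases $(i,j)=(2,0)$ and $(1,-1)$, we get
$$t_{30}-t_{21}+u_0=\Theta u_1,\qquad\text{where }\Theta=t_{20}+t_{1,-1}.$$

By (16), $\operatorname{tr}\hat X=t_{30}$ and $\operatorname{tr}\hat Y=t_{21}$. Also $\hat Y^{-1}\hat E=X^{-1}$ and $\hat X\hat Y^{-2}\hat E=X^2Y^{-1}X^{-2}$. Therefore
$$u_1\circ\mathcal R^2=\Theta u_1-u_0,\qquad u_0\circ\mathcal R^2=u_1. \tag{19}$$

At $\zeta$ we have $u_1=0$, because $Y$ is conjugate to $X$. Moreover $du_1\ne0$ there. To see this, keep $X$ and $s$ fixed and replace $Y$ by $Y(I+\epsilon N)$, where $N$ is nilpotent with kernel the line representing $s$. Then $\operatorname{tr}(YN)\neq0$, because $Y(s)\ne s$.

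Differentiating (19), we see that $du_0$ and $du_1$ span a nonzero invariant subspace of $T_\zeta^*\mathcal M_\beta$. On this subspace, the transpose of $D\mathcal R^2$ is annihilated by the polynomial $z^2-\Theta(\zeta)z+1$. It remains to show that $0<\Theta(\zeta)<2$.

Put $x=\operatorname{tr}G$ and $y=\operatorname{tr}F$. By (15),
$$\operatorname{tr}FG=x,\qquad\operatorname{tr}G_1F=x(y-1),\qquad y=\operatorname{tr}G_1^2F=x^2(y-1)-y.$$
So $x^2=2y/(y-1)$. For the pair (17), we have $X^2E=G_1^2$ and $XY^{-1}E=G^2$. Hence
$$\Theta(\zeta)=2(x^2-2)=\frac4{y-1}.$$

Since $c<1$, (14) gives $v<0$. Thus
$$y=\frac{1+c}{1+v}=2-\frac{(1-\lambda)v}{1+v}>2.$$
The commutator has trace $\pm(c+c^{-1})$. By Fricke's identity, this trace equals $2x^2+y^2-x^2y-2$. Substituting for $x^2$ gives
$$c+c^{-1}=2+\frac{(y-2)^2(y+1)}{y-1}.$$
For $2<y\le3$, the right side is at most $4$. But $\beta>2\log(2+\sqrt3)$ means that $c+c^{-1}>4$. Hence $y>3$ and $0<\Theta(\zeta)<2$.

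Therefore $D\mathcal R^2$ has the non-real eigenvalues $e^{\pm i\vartheta}$, where $\cos\vartheta=2/(y-1)$. ∎
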